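# All growth exponents of the independence series, and a gap of $N^{1-o(1)}$ to the Shannon capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alon and Lubetzky showed that the first $k$ strong powers of an $N$-vertex graph can underestimate its Shannon capacity by a factor $N^{1/(k+1)-o(1)}$. They asked whether the factor is always at most $N^{1/k+o(1)}$. We show that it can be $N^{1-o(1)}$ for every fixed $k$, which is optimal. The case $k=1$ answers a question of Alon and Orlitsky. More generally, we determine all functions $f$ for which there are graphs with $\alpha(G^k)=N^{f(k)+o(1)}$ for every fixed $k$.

## 1. Introduction

In the strong product $G\boxtimes H$, two distinct pairs are adjacent if they are equal or adjacent in each coordinate. Write $G^k$ for the $k$-th strong power, and put
$$a_k(G)=\alpha(G^k)^{1/k},\qquad \Theta(G)=\sup_k a_k(G).$$
The sequence $(a_k)$ is the *independence series* of $G$, and $\Theta(G)$ is its Shannon capacity. We use the elementary inequalities
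$$\alpha(G)\,\alpha(H)\le \alpha(G\boxtimes H)\le \alpha(G)\,|V(H)|. \tag{1}$$

### Previous results

Alon and Orlitsky [4] showed that $\Theta(G)/\alpha(G)$ can be $N^{1/2-o(1)}$ for an $N$-vertex graph. They asked whether this is the largest possible ratio.

Alon and Lubetzky [3] constructed, for every fixed $\nu$, graphs with $a_k=O(\log N)$ for $k<\nu$ and $a_\nu\ge N^{1/\nu}$. Hence $\Theta/\max_{i\le k}a_i$ can be $N^{1/(k+1)-o(1)}$. They also showed that the series can jump at any finite set of prescribed places. In [3, Section 4] they asked whether, for fixed $k\ge2$, the number $\max_{i\le k}a_i$ always approximates $\Theta$ within a factor $N^{1/k+o(1)}$.

In 2026 OpenAI proved the multicolour Ramsey bound $R_k(3)\ge (ck^{1/3}/\log k)^k$; see [7] for an account and an extension. By the correspondence in [5], this shows that $\Theta$ is unbounded on graphs with $\alpha=2$. Such graphs have $\Theta=O(N^{1/3})$, however (see [2]). To my knowledge, the exponents $1/2$ and $1/(k+1)$ above have not been improved.

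### New results

**Theorem 1.** Fix integers $2\le\nu\le m$ and $\varepsilon>0$. For every sufficiently large $N$ there is an $N$-vertex graph $G$ with
$$\alpha(G^k)\le N^{\varepsilon}\quad(1\le k<\nu),\qquad\qquad \alpha(G^k)\ge \Big(\frac N{2m}\Big)^{k-\nu+1}\quad(\nu\le k\le m).$$

By (1), every graph satisfies $\alpha(G^k)\le N^{k-\nu+1}\alpha(G^{\nu-1})$. So the exponent $k-\nu+1$ is optimal for all $\nu\le k\le m$ simultaneously. The theorem of [3] attains it at $k=\nu$. Since $\Theta\le N$, taking $m$ large and $\varepsilon$ small gives the following.

**Corollary 2.** For every fixed $k\ge1$,
$$\max_{|V(G)|=N}\ \frac{\Theta(G)}{\max_{i\le k}a_i(G)}=N^{1-o(1)}.$$

This answers both questions above in the negative. Our bound on the early terms is $N^{o(1)}$, where [3] has $O(\log N)$. This does not affect the exponent of the ratio. I do not know whether logarithmic early terms are compatible with capacity $N^{1-o(1)}$.

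The next theorem shows that, at the level of exponents, (1) is the only constraint on the independence series. Call $f:\mathbb Z_{\ge0}\to\mathbb R_{\ge0}$ *admissible* if, for all $j,k\ge0$,
$$f(0)=0,\qquad f(j+k)\ge f(j)+f(k),\qquad f(k+1)\le f(k)+1.$$

**Theorem 3.** For $f:\mathbb Z_{\ge0}\to\mathbb R_{\ge0}$ with $f(0)=0$, the following are equivalent.

- (a) $f$ is admissible.
- (b) There are $N$-vertex graphs $G_N$ with $\alpha(G_N^k)=N^{f(k)+o(1)}$ for every fixed $k\ge1$, as $N\to\infty$.
- (c) There are graphs as in (b) that also satisfy $\Theta(G_N)=N^{1-o(1)}$.

For example, the multiple-jump theorem of [3] follows by taking $f(k)=\sum_i\lambda_i\max(k-\nu_i+1,0)$, with rapidly increasing positive $\lambda_i$ of sum at most $1$.

Both theorems come from one construction. For words $x,y$ with the same index set, let $\operatorname{diff}(x,y)$ be the set of positions where they differ.

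**Theorem 4.** Let $\Omega$ be a nonempty finite set, and let $\Delta$ be a nonempty collection of subsets of $\Omega$ that is closed under taking subsets. Let $K\in\mathbb N$ and $\eta>0$. There is $d\in\mathbb N$ such that, for every sufficiently large $q$, there are graphs $G_i$ $(i\in\Omega)$, each on $n=q^d$ vertices, with the following properties.

- **(A)** If $\emptyset\ne J\subseteq\Omega$ and $C\subseteq[q]^J$ satisfies $\operatorname{diff}(x,y)\notin\Delta$ for all distinct $x,y\in C$, then
$$\alpha\big(\boxtimes_{i\in J}G_i\big)\ge |C|^d.$$
- **(B)** If $1\le t\le K$ and $\{i_1,\dots,i_t\}\in\Delta$, with repetitions allowed, then
$$\alpha(G_{i_1}\boxtimes\dots\boxtimes G_{i_t})\le n^\eta.$$

The vertices of $G_i$ are words indexed by the leaves of a tree, and adjacency depends only on where two words differ. Section 2 reduces upper bounds for such graphs to a problem on union-closed families. Section 3 treats one level of the tree. Section 4 proves Theorem 4, and Section 5 deduces Theorems 1 and 3.

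**Related ideas.** Lemma 5 is a consequence of Füredi's intersection-semilattice theorem [6]; we give a short direct proof. Placing a code across the parts of a disjoint union is a device used in [1] and [3], there with repetition codes. For $|\Omega|=4$ and $\Delta$ the sets of size at most one, our construction also gives four-colourings that violate the multicolour Erdős–Hajnal conjecture for the rainbow triangle. That conjecture was recently disproved in [8], and I claim no novelty for this consequence. The proofs below use none of these papers.

## 2. Graphs defined by sets of differing positions

A *family on* a finite set $E$ is a collection, possibly empty, of **nonempty** subsets of $E$. A *transversal* of a family $\mathcal U$ is a set meeting all its members. Let $\tau(\mathcal U)$ be the least size of a transversal, so $\tau(\emptyset)=0$.

For a family $\mathcal F$ on $E$, let $G_q(\mathcal F)$ be the graph on $[q]^E$ in which $x$ and $y$ are adjacent if and only if $\operatorname{diff}(x,y)\in\mathcal F$. Define
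$$\rho(\mathcal F)=\max\{\tau(\mathcal U):\ \mathcal U\text{ is a union-closed family on }E,\ \ \mathcal U\cap\mathcal F=\emptyset\}.$$

**Lemma 5.** We have $\alpha(G_q(\mathcal F))\le c\,q^{\rho(\mathcal F)}$, where $c$ depends only on $|E|$.

*Proof.* Put $h=|E|$ and $\lambda=4^{h+1}$. For $B\subseteq[q]^E$ let
$$\mathcal D(B)=\{\operatorname{diff}(x,y):x,y\in B,\ x\ne y\}.$$
Let $A$ be a maximum independent set. Choose $B\subseteq A$ maximizing $|B|\lambda^{-|\mathcal D(B)|}$. Then $|A|\le\lambda^{2^h}|B|$, and
$$B'\subseteq B,\quad |B'|>|B|/\lambda\quad\Longrightarrow\quad \mathcal D(B')=\mathcal D(B). \tag{2}$$

We claim that $\mathcal D(B)$ is union-closed. Let $S,T\in\mathcal D(B)$. Let $B_1$ consist of those $y\in B$ for which some $x\in B$ has $\operatorname{diff}(x,y)=S$, and fix such a word $x(y)$ for each $y\in B_1$. Since $S\notin\mathcal D(B\setminus B_1)$, (2) gives $|B_1|\ge|B|/2$.

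Choose independent uniformly random subsets $R_a\subseteq[q]$ for $a\in S$, and put
$$B_2=\{y\in B_1:\ y_a\in R_a\text{ and }x(y)_a\notin R_a\text{ for all }a\in S\}.$$
The expected size of $B_2$ is $4^{-|S|}|B_1|>|B|/\lambda$. Fix a choice with $|B_2|>|B|/\lambda$. By (2) there are $y,z\in B_2$ with $\operatorname{diff}(y,z)=T$.

For $a\in S$ we have $z_a\in R_a$ and $x(y)_a\notin R_a$. Outside $S$, the words $x(y)$ and $y$ agree. Hence $\operatorname{diff}(x(y),z)=S\cup T$, which proves the claim.

As $B$ is independent, $\mathcal D(B)$ is disjoint from $\mathcal F$. So it has a transversal of size at most $\rho(\mathcal F)$. Restriction to the positions of this transversal is injective on $B$. Thus $|B|\le q^{\rho(\mathcal F)}$. ∎

## 3. A composition lemma

For $F\subseteq E\times[b]$, define its *fibres* and its *projection* by
$$F[a]=\{u\in[b]:(a,u)\in F\},\qquad \pi(F)=\{a\in E:F[a]\ne\emptyset\}.$$
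For families $\mathcal F$ on $E$ and $\mathcal C$ on $[b]$, define a family on $E\times[b]$ by
$$\mathcal F\circ\mathcal C=\{F:\ \pi(F)\in\mathcal F,\text{ and }F[a]\in\mathcal C\text{ for all }a\in\pi(F)\}.$$
We show that composing with a random $\mathcal C$ barely increases the ratio of $\rho$ to the size of the ground set.

**Lemma 6.** Let $h,M\in\mathbb N$ and $\gamma>0$. For all sufficiently large $b$, the nonempty subsets of $[b]$ can be coloured with $M$ colours so that
$$\rho(\mathcal F\circ\mathcal C)\le b\,(\rho(\mathcal F)+\gamma)$$
for each of the $M$ colour classes $\mathcal C$ and every family $\mathcal F$ on a set of size at most $h$.

*Proof.* Put $r=\lceil2\log_2b\rceil$ and $s=hr$. Take $b$ large enough that $r\le b$ and $2^hs\le\gamma b$.

**Step 1: the colouring.** Consider an array of nonempty sets $S_{a,j}\subseteq[b]$, indexed by $a\in[p]$ and $j\in[r]$, where $1\le p\le h$. For nonempty $J\subseteq[r]$ put $S_{a,J}=\bigcup_{j\in J}S_{a,j}$. Call the array *free* if the map $J\mapsto S_{a,J}$ is injective for each $a$. We find a colouring with the following property.

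> $(*)$ For every free array and every colour, there is a nonempty $J\subseteq[r]$ such that $S_{1,J},\dots,S_{p,J}$ all have that colour.

Colour the sets independently and uniformly at random. Fix a free array and a colour. Say that $J$ and $J'$ *conflict* if $S_{a,J}=S_{a',J'}$ for some $a,a'$. By freeness, each $J$ conflicts with at most $h^2$ sets $J'$, including itself. So we can choose at least $(2^r-1)/h^2$ pairwise non-conflicting sets $J$.

For these $J$, the events that all of $S_{1,J},\dots,S_{p,J}$ have the given colour are independent, and each has probability at least $M^{-h}$. There are at most $h2^{hrb}$ arrays. Hence $(*)$ fails with probability at most
$$Mh\,2^{hrb}\exp\Big(-\frac{2^r-1}{h^2M^h}\Big).$$
This tends to $0$, because $2^r\ge b^2$ and $rb=O(b\log b)$. Fix a colouring satisfying $(*)$.

**Step 2: rich projections.** Let $\mathcal C$ be a colour class, and let $\mathcal F$ be a family on $E$, where $|E|\le h$. Let $\mathcal U$ be a union-closed family on $E\times[b]$ that is disjoint from $\mathcal F\circ\mathcal C$. We must bound $\tau(\mathcal U)$.

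For nonempty $P\subseteq E$, put
$$\mathcal U_P=\{F\in\mathcal U:\pi(F)=P\}.$$
This family is union-closed. Call $P$ *rich* if $\tau(\mathcal U_P)>s$. Equivalently, every set of at most $s$ points is disjoint from some member of $\mathcal U_P$.

The family $\mathcal R$ of rich sets is union-closed. Indeed, if $F\in\mathcal U_P$ and $F'\in\mathcal U_{P'}$ both avoid a set $Z$, then so does $F\cup F'\in\mathcal U_{P\cup P'}$.

Let $H$ be a minimum transversal of $\mathcal R$. Then $H\times[b]$ meets every member of $\mathcal U$ whose projection is rich. For each other $P$, the family $\mathcal U_P$ has a transversal of size at most $s$. Therefore
$$\tau(\mathcal U)\le b\,\tau(\mathcal R)+2^hs\le b\,(\tau(\mathcal R)+\gamma).$$
It remains to show that $\mathcal R\cap\mathcal F=\emptyset$, since then $\tau(\mathcal R)\le\rho(\mathcal F)$.

**Step 3: no rich set lies in $\mathcal F$.** Let $P$ be rich. For $|Z|\le s$, let $U(Z)$ be the union of all members of $\mathcal U_P$ disjoint from $Z$. Then $U(Z)\in\mathcal U_P$.

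Among the sets $Z\subseteq P\times[b]$ with exactly $r$ points over each $a\in P$, choose one minimizing $|U(Z)|$. We claim that
$$U(Z\setminus\{z\})\cap Z=\{z\}\qquad\text{for every }z\in Z. \tag{3}$$
If this fails for some $z$, then $U(Z\setminus\{z\})$ avoids all of $Z$, and so equals $U(Z)$. Since $U(Z)$ has projection $P$, it contains a point $z'$ over the same element of $P$ as $z$. Note that $z'\notin Z$. The set $Z'=(Z\setminus\{z\})\cup\{z'\}$ again has $r$ points over each $a\in P$, and
$$U(Z')\subseteq U(Z\setminus\{z\})\setminus\{z'\}=U(Z)\setminus\{z'\}.$$
This contradicts minimality and proves (3).

List the points of $Z$ over $a$ as $z_{a,1},\dots,z_{a,r}$. For nonempty $J\subseteq[r]$ put
$$F_J=\bigcup_{j\in J}\ \bigcup_{a\in P}U(Z\setminus\{z_{a,j}\})\ \in\ \mathcal U_P.$$
By (3), $F_J\cap Z=\{z_{a,j}:a\in P,\ j\in J\}$. So for each $a\in P$, the fibre $F_J[a]$ determines $J$. Thus the array $S_{a,j}=F_{\{j\}}[a]$, with rows indexed by $P$, is free, and $S_{a,J}=F_J[a]$.

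By $(*)$ there is a $J$ with $F_J[a]\in\mathcal C$ for all $a\in P$. If $P$ were in $\mathcal F$, then $F_J$ would lie in both $\mathcal U$ and $\mathcal F\circ\mathcal C$. Hence $P\notin\mathcal F$. ∎

## 4. Proof of Theorem 4

### The construction

Put $m=|\Omega|$ and $\gamma=\eta/(2m)$. Let $E_0$ be a one-point set, and let $\mathcal F_i^0=\{E_0\}$ for each $i\in\Omega$.

For $\ell=1,\dots,m$ in turn, apply Lemma 6 with $h=K|E_{\ell-1}|$, $M=|\Delta|$ and $\gamma$. Use the members of $\Delta$ as the colours. This gives an integer $b_\ell$ and a colouring
$$\chi_\ell:\ 2^{[b_\ell]}\setminus\{\emptyset\}\to\Delta.$$
Define
$$E_\ell=E_{\ell-1}\times[b_\ell],\qquad \mathcal F_i^\ell=\mathcal F_i^{\ell-1}\circ\{S:\ i\in\chi_\ell(S)\}.$$
Finally put $d=|E_m|$ and $G_i=G_q(\mathcal F_i^m)$. Neither $d$ nor the families depend on $q$.

We regard $E_0,\dots,E_m$ as the levels of a rooted tree. The children of $v\in E_{\ell-1}$ are the nodes $(v,u)$ with $u\in[b_\ell]$, and $E_m$ is the set of leaves.

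### Proof of (A)

A vertex of $\boxtimes_{i\in J}G_i$ is an array $x=(x_{i,v})$, with a row $x_i$ for each $i\in J$ and a column for each leaf $v$. There are $|C|^d$ arrays whose columns all belong to $C$. We show that they form an independent set.

Suppose two distinct such arrays $x,y$ are adjacent. For each $i\in J$, the set $F_i^m=\operatorname{diff}(x_i,y_i)$ is then empty or in $\mathcal F_i^m$. Put $F_i^{\ell-1}=\pi(F_i^\ell)$ for $\ell=m,\dots,1$. Each $F_i^\ell$ is empty or in $\mathcal F_i^\ell$. For a node $v\in E_\ell$, define
$$Z(v)=\{i\in J:\ v\in F_i^\ell\}.$$
For an internal node $v$, the set $Z(v)$ is the union of the sets $Z(w)$ over its children $w$. At the root it is nonempty, since $x\neq y$.

At a leaf, $Z(v)$ is the set of positions where two words of $C$ differ, so it is empty or outside $\Delta$. Since $\Delta$ is closed under taking subsets, it follows that
$$Z(v)\ne\emptyset\ \Longrightarrow\ Z(v)\notin\Delta\qquad\text{for every node }v. \tag{4}$$

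We claim that every internal node $v\in E_{\ell-1}$ with $Z(v)\ne\emptyset$ has a child $w$ with $\emptyset\ne Z(w)\subsetneq Z(v)$. Otherwise each child $w$ has $Z(w)=\emptyset$ or $Z(w)=Z(v)$. Then the fibres $F_i^\ell[v]$, for $i\in Z(v)$, are all equal to one nonempty set $S$. By the definition of $\mathcal F_i^\ell$, every $i\in Z(v)$ belongs to $\chi_\ell(S)$. Thus $Z(v)\subseteq\chi_\ell(S)\in\Delta$, contradicting (4).

Starting at the root and applying the claim $m$ times gives a strictly decreasing chain of $m+1$ nonempty subsets of $\Omega$. This is impossible, since $|\Omega|=m$.

### Proof of (B)

Let $I=\{i_1,\dots,i_t\}\in\Delta$. Let $\mathcal H^0$ consist of all nonempty subsets of $[t]\times E_0$. Define families on $[t]\times E_\ell$ by
$$\mathcal H^\ell=\mathcal H^{\ell-1}\circ\{S:\chi_\ell(S)=I\}.$$
We have $\rho(\mathcal H^0)=0$. Since $t\le K$, Lemma 6 gives $\rho(\mathcal H^\ell)\le b_\ell(\rho(\mathcal H^{\ell-1})+\gamma)$, and hence
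$$\frac{\rho(\mathcal H^\ell)}{|E_\ell|}\le\frac{\rho(\mathcal H^{\ell-1})}{|E_{\ell-1}|}+\gamma.$$
Therefore $\rho(\mathcal H^m)\le m\gamma d=\eta d/2$.

If $F\in\mathcal H^\ell$ and $j\in[t]$, then the row $\{v\in E_\ell:(j,v)\in F\}$ is empty or in $\mathcal F_{i_j}^\ell$. This is clear for $\ell=0$ and follows by induction. Indeed, the projection of the row is the $j$-th row of $\pi(F)\in\mathcal H^{\ell-1}$, and each of its nonempty fibres has colour $I$, which contains $i_j$.

Consequently $G_q(\mathcal H^m)$ is a spanning subgraph of $G_{i_1}\boxtimes\dots\boxtimes G_{i_t}$. By Lemma 5,
$$\alpha(G_{i_1}\boxtimes\dots\boxtimes G_{i_t})\le c\,q^{\eta d/2},$$
with $c$ independent of $q$. For large $q$ this is at most $q^{\eta d}=n^\eta$, for each of the finitely many choices of $i_1,\dots,i_t$. ∎

## 5. Proofs of Theorems 1 and 3

We use two standard facts.

**Reed–Solomon codes.** Let $q\ge s$ be prime and $0\le r\le s$. Evaluating the polynomials of degree less than $r$ at $s$ distinct points of $\mathbb F_q$ gives $q^r$ words of length $s$. Any two of them differ in more than $s-r$ positions. For $r=0$ the code consists of one word.

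**Padding.** Adding a new vertex with the same closed neighbourhood as an existing vertex changes no $\alpha(G^k)$. Indeed, replacing the new vertex by the old one in every coordinate maps an independent set injectively onto an independent set. Also, for fixed $g,D\in\mathbb N$ and all large $N$, the prime number theorem gives a prime $q$ with $N/2\le gq^D\le N$. So a construction on $gq^D$ vertices can be padded to exactly $N$ vertices, at most doubling its order.

### Proof of Theorem 1

Apply Theorem 4 with
$$\Omega=[m],\qquad \Delta=\{I\subseteq[m]:|I|<\nu\},\qquad K=\nu-1,\qquad \eta=\varepsilon/2.$$
Choose a prime $q$ such that $n=q^d$ satisfies $N/2\le mn\le N$. Let $G$ be the disjoint union of $G_1,\dots,G_m$. Then $G^k$ is the disjoint union of the $m^k$ products $G_{i_1}\boxtimes\dots\boxtimes G_{i_k}$.

For $k<\nu$, (B) gives $\alpha(G^k)\le m^kn^{\varepsilon/2}\le N^\varepsilon$ when $N$ is large.

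For $\nu\le k\le m$, take a Reed–Solomon code of length $k$ with $q^{k-\nu+1}$ words. Distinct words differ in at least $\nu$ positions. By (A),
$$\alpha(G^k)\ge\alpha(G_1\boxtimes\dots\boxtimes G_k)\ge n^{k-\nu+1}\ge \Big(\frac{N}{2m}\Big)^{k-\nu+1}.$$
Finally, pad $G$ to $N$ vertices. ∎

### Proof of Theorem 3

Clearly (c) implies (b), and (b) implies (a) by (1). To show that (a) implies (c), we first realize finite prefixes of $f$.

**Proposition 7.** Let $f$ be admissible, $K\in\mathbb N$ and $\varepsilon>0$. For every sufficiently large $N$ there is an $N$-vertex graph $G$ with
$$|\log_N\alpha(G^k)-f(k)|\le\varepsilon\qquad(1\le k\le K).$$

*Proof.* Fix an integer $L>1/\varepsilon$. For $j\in[K]$ put
$$\Omega_j=\{j\}\times[j]\times[L],\qquad r_j=\lfloor Lf(j)\rfloor.$$
Admissibility gives $0\le r_j\le jL=|\Omega_j|$. Let $\Omega=\bigcup_j\Omega_j$ and
$$\Delta=\{I\subseteq\Omega:\ |I\cap\Omega_j|\le jL-r_j\text{ for all }j\in[K]\}.$$
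Apply Theorem 4 with $KL$ in place of $K$, with $\eta=1$, and with $q$ a large prime. For $1\le i\le j\le K$ put
$$H_{j,i}=\boxtimes_{\ell=1}^L G_{(j,i,\ell)}.$$
Let $G$ be the disjoint union of these $g=K(K+1)/2$ graphs. It has $gn^L$ vertices. We show that
$$n^{Lf(k)-1}\le\alpha(G^k)\le g^k\,n^{Lf(k)+1}\qquad(1\le k\le K). \tag{5}$$

*Lower bound.* The graph $G^k$ has the induced subgraph
$$H_{k,1}\boxtimes\dots\boxtimes H_{k,k}=\boxtimes_{\omega\in\Omega_k}G_\omega.$$
Take a Reed–Solomon code indexed by $\Omega_k$ with $q^{r_k}$ words. Distinct words differ in more than $kL-r_k$ positions. So (A) gives $\alpha(G^k)\ge n^{r_k}\ge n^{Lf(k)-1}$.

*Upper bound.* The graph $G^k$ is a disjoint union of $g^k$ products of the graphs $H_{j,i}$. Consider one such product $X$, in which $H_{j,i}$ occurs $k_{j,i}$ times, so that $\sum_{j,i}k_{j,i}=k$. Give the index $(j,i,\ell)\in\Omega$ the weight $k_{j,i}$. Then $X$ is a product of $kL\le KL$ graphs $G_\omega$, and each $G_\omega$ occurs as often as the weight of $\omega$.

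Let $R_j$ consist of $r_j$ indices of smallest weight in $\Omega_j$. Put $R=\bigcup_jR_j$, and let $w$ be the total weight of $R$. Since $\Omega\setminus R\in\Delta$, (B) shows that the product of the factors indexed outside $R$ has independence number at most $n$. This also holds if there are no such factors. By (1),
$$\alpha(X)\le n^{w+1}.$$

To bound $w$, let $\beta_{j,t}=|\{i\in[j]:k_{j,i}\ge t\}|$ for $t\ge1$. Exactly $L(j-\beta_{j,t})$ indices of $\Omega_j$ have weight less than $t$. So the number of indices of $R_j$ with weight at least $t$ is
$$\max\{0,\ r_j-L(j-\beta_{j,t})\}\le L f(\beta_{j,t}).$$
Here we used $f\ge0$ and $f(j)\le f(\beta)+j-\beta$ for $\beta\le j$. Summing over $j$ and $t$, and using superadditivity,
$$w\le L\sum_{j,t}f(\beta_{j,t})\le Lf\Big(\sum_{j,t}\beta_{j,t}\Big)=Lf(k).$$
This proves (5).

Choose $q$ with $N/2\le gn^L\le N$, and pad $G$ to $N$ vertices. Then (5) gives $|\log_N\alpha(G^k)-f(k)|\le 1/L+o(1)$, which is at most $\varepsilon$ for large $N$. ∎

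Now let $f$ be admissible. For $K\in\mathbb N$ define
$$f_K(k)=\begin{cases}f(k),&k\le K,\\ f(K)+k-K,&k\ge K.\end{cases}$$
Its increments are at most $1$, and $f(k)\le f_K(k)\le k$. It is also superadditive:

- If $j,k\le K$, then $f_K(j+k)\ge f(j+k)\ge f_K(j)+f_K(k)$.
- If, say, $j\ge K$, then $f_K(j+k)=f_K(j)+k\ge f_K(j)+f_K(k)$.

So $f_K$ is admissible. Apply Proposition 7 to its first $K^2$ values, with $\varepsilon=1/K$. For every $N$ beyond some threshold $N_0(K)$, we obtain an $N$-vertex graph $G$ with
$$|\log_N\alpha(G^k)-f(k)|\le\frac1K\qquad(1\le k\le K)$$
and
$$\log_N\Theta(G)\ge\frac{f_K(K^2)-1/K}{K^2}\ge1-\frac2K.$$
Let $K=K(N)$ tend to infinity slowly enough that $N\ge N_0(K(N))$ for all large $N$. The resulting graphs satisfy (c). ∎
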